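\documentclass[10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{tcolorbox}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cmr}{\textsc{ConstrainedMR}}
\newcommand{\mvd}{\textsc{Metric Violation Distance}}
\newcommand{\ccc}{\textsc{ConstrainedCC}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\viol}{\operatorname{viol}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\hd}{\hat d}

\title{A Fast Combinatorial $(12+\varepsilon)$-approximation for\\ Constrained Metric Repair}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
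\maketitle

\begin{abstract}
In \textsc{Constrained Metric Repair}, every pair among $n$ points has an observed distance and an interval of permitted values. The task is to restore the triangle inequality by changing as few distances as possible, without leaving any interval. Special cases include \textsc{Constrained Correlation Clustering}, increase-only metric repair, and \mvd{}. We give a deterministic $(12+\varepsilon)$-approximation that runs in $\tilde O(n^3)$ time. To our knowledge, this is the first constant-factor approximation that respects the intervals. It is also the first to run in near-cubic time even without them, where earlier algorithms of this speed lose a logarithmic factor. The algorithm calls no linear programming solver: it applies multiplicative weights to triangles and then computes shortest paths. It also handles asymmetric distances. For instances without constraints, a sharper analysis gives a factor of $6+\varepsilon$.
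\end{abstract}

\section{Introduction}
Given a table of distances between $n$ points, \mvd{} asks for the smallest number of entries that must be changed to obtain a metric~\cite{GJ17,FRV18}. In practice the entries cannot always be changed freely. Some are known exactly, some are known to be underestimates, and others come with error bars.

This paper studies \textsc{Constrained Metric Repair} (\cmr{}), in which the repaired value of each pair must lie in a given interval around its observed value. Bandyapadhyay et al.~\cite{BLL26} introduced the problem under the name \textsc{Interval Metric Violation}. Our main result is a deterministic $\tilde O(n^3)$-time $(12+\varepsilon)$-approximation for \cmr{}, for any constant $\varepsilon>0$. The input consists of integers between $0$ and $W$, and $\tilde O$ hides factors that are polylogarithmic in $nW$. Up to these factors, the runtime equals the cost of checking every triangle once. We first review what is known about repair with and without constraints.

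\subsection{Prior work}
\textbf{Repair without constraints.}
Fan, Raichel, and Van Buskirk~\cite{FRV18} showed that \mvd{} is as hard to approximate as \textsc{Vertex Cover}, and gave an $O(\OPT^{1/3})$-approximation. Cohen-Addad, Fan, Lee, and de Mesmay~\cite{CFLM22} obtained a randomized $O(\log n)$-approximation in $O(n^3)$ time by pivoting, and showed that their analysis is tight. Running their algorithm on a linear kernel improves the factor to $O(\log \OPT)$~\cite{BLL26}. When the output must be an ultrametric, a factor of $5$ is known~\cite{CG24,AKLL25}.

Minimizing the $\ell_1$ norm of the change, in place of the number of changes, is a linear program (LP) with $\Theta(n^3)$ constraints~\cite{BDST08}. Gilbert and Jain~\cite{GJ17} used this LP as a heuristic for sparse repair. It is expensive to solve exactly, and a solution that is merely close to optimal in value may change every entry.

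\textbf{Repair with constraints.}
If distances may only decrease, shortest paths give an optimal repair. If they may only increase, the problem is again as hard as \textsc{Vertex Cover}, and an $O(\OPT^{1/3})$-approximation is known~\cite{FRV18}. For general intervals, Bandyapadhyay et al.~\cite{BLL26} gave a $2^{O(\OPT)}n^{O(1)}$-time exact algorithm and a kernel with $O(\OPT)$ points.

\textbf{Two distance values.}
Suppose every observed distance is $0$ or $1$, and some of them are frozen. This is \textsc{Constrained Correlation Clustering} (\ccc{}), where frozen zeros are called \emph{friendly} and frozen ones \emph{hostile}. Van Zuylen and Williamson~\cite{vZW09} gave a $3$-approximation using a large LP, and Fischer et al.~\cite{FKKT25} gave a $16$-approximation in $\tilde O(n^3)$ time. Veldt~\cite{Vel25} achieved $3+\varepsilon$ in $\tilde O(n^3)$ time by building the hard constraints into a covering LP that can be approximated combinatorially. The factor has since been lowered further~\cite{AKV26,CX26}. It is natural to ask whether such a result extends to arbitrary distances.
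\begin{tcolorbox}[width=\linewidth,boxsep=3pt,left=2pt,right=1pt,top=1pt,bottom=1pt]
\textbf{Question.} \textit{Can metric repair with hard constraints be approximated within a constant factor, and can this be done in $\tilde O(n^3)$ time?}
\end{tcolorbox}
\noindent Bandyapadhyay et al.~\cite{BLL26} list the existence of a constant-factor approximation as open even with no constraints and no bound on the polynomial runtime.

\subsection{Our approach and contributions}
We answer both parts of the question affirmatively. Our outline resembles Veldt's algorithm for \ccc{}~\cite{Vel25}. We put the instance in a consistent form, write a covering LP that has two variables per pair and incorporates the hard constraints, and attack it with multiplicative weights. In the analysis, we sort pairs into classes and count each obstruction from both of its ends. Two steps differ from that algorithm.

The first is the rounding. Pivoting loses a logarithmic factor on general distances~\cite{CFLM22}, so we instead bound the support of an optimal LP solution. The dual solution is a flow along cycles. A pair held at an endpoint of its interval can carry arbitrarily much of this flow, and the main technical step (Lemma~\ref{lem:count}) is a counting inequality that is unaffected by such pairs. It looks at two modified pairs joined by an arbitrarily long link, much as a \emph{dangerous pair} in~\cite{FKKT25,Vel25} consists of two edges joined through a supernode.

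The second is the solver. A small error in the objective says nothing about the support. We therefore compute a point that is very close to an \emph{exact} optimum of a slightly perturbed problem, and prove that the support bound survives the perturbation. The hard constraints enter here too: it is the consistent form that allows us to enforce the triangle inequalities with a penalty of size only $O(\OPT)$, and the runtime depends on this.

Several ingredients are borrowed. Bounding a support by complementary slackness appears in~\cite{AKLL25}. Charging to the chords of long cycles is in the spirit of~\cite{CSS08}. Gluing distributions along a shared pair to bound their entropy is familiar from work on Sidorenko's conjecture~\cite{Sze14}. The perturbation is a constructive form of Ekeland's variational principle~\cite{Eke74}, similar to the recursive regularization of~\cite{AZ18}.

Section~\ref{sec:special} improves the factor to $6+\varepsilon$ for instances without constraints, and extends the main result to ultrametrics.

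\section{Technical Preliminaries for \cmr{}}

\subsection{Concepts and terminology}
Let $V$ be a set of $n\ge3$ nodes. A \emph{pair} is an ordered pair of distinct nodes. A \emph{metric} assigns a value $d_p\ge0$ to each pair $p$ so that $d_{ac}\le d_{ab}+d_{bc}$ for all distinct $a,b,c$. We do not require symmetry; the symmetric problem is covered at the end of Section~\ref{sec:analysis}. For nonnegative pair lengths $b$, let $\dist_b$ be the shortest path metric.

An instance consists of integers $0\le A^0_p\le w^0_p\le B^0_p\le W$ for each pair $p$. A metric $d$ is \emph{feasible} if $A^0\le d\le B^0$. Its cost is the number of pairs with $d_p\ne w^0_p$, and $\OPT$ is the minimum cost. A pair with no upper bound can be given $B^0_p=W$, because truncating a metric at $W$ yields a metric.

For a set $U$ of pairs, let $[a^U_p,b^U_p]$ equal $[A^0_p,B^0_p]$ if $p\in U$, and $[w^0_p,w^0_p]$ otherwise. We call $U$ \emph{valid} if some feasible metric agrees with $w^0$ outside $U$.

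\begin{lemma}[cf.~\cite{BLL26}]\label{lem:valid}
$U$ is valid if and only if $a^U\le \dist_{b^U}$. In that case $\dist_{b^U}$ is feasible and has cost at most $|U|$.
\end{lemma}
\begin{proof}
A metric $d$ with $a^U\le d\le b^U$ satisfies $d\le\dist_{b^U}$. Conversely, $\dist_{b^U}$ is a metric and is at most $b^U$.
\end{proof}

Applying the lemma to the set of all pairs and to the empty set tests, in $O(n^3)$ time, whether the instance is feasible and whether $\OPT=0$. From now on we assume that it is feasible and that $\OPT\ge1$.

\subsection{Consistent form}
We propagate the upper bounds along paths and shift all values away from zero.
\begin{definition}[Consistent form]
Let $\zeta$ be the largest power of two with $\zeta\le 1/(4n)$. For every pair $p$, define
\[
A_p=A^0_p+\zeta,\qquad B_p=\dist_{B^0}(p)+\zeta,\qquad w_p=\min\{w^0_p+\zeta,\,B_p\}.
\]
Let $X=\{d: A\le d\le B\}$, and let $U_0=\{p: w_p\ne w^0_p+\zeta\}$ be the set of \emph{forced} pairs.
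\end{definition}
Note that $w\in X$ and that $B$ is a metric. For the analysis, fix an optimal solution, let $S$ be the set of $\OPT$ pairs that it changes, and let $d^*$ be this solution with $\zeta$ added to every entry. Every feasible metric is at most $\dist_{B^0}$, so
\begin{equation}\label{eq:dstar}
d^*\text{ is a metric in }X,\qquad U_0\subseteq S,\qquad d^*_p=w_p\ \text{ for all }p\notin S.
\end{equation}

\subsection{Arcs, words, and tight cycles}\label{sec:words}
Each pair $p=ab$ gives two \emph{arcs}: a \emph{forward} arc from $a$ to $b$ and a \emph{backward} arc from $b$ to $a$. For an arc $e$, we write $\bar e$ for its pair, and set $s(e)=1$ if $e$ is forward and $s(e)=-1$ if $e$ is backward.

Fix a metric $\rho$ with positive entries and a number $\Lambda>\max_p\rho_p$. For any metric $d$, let $\ell_d(e)=d_{\bar e}$ if $e$ is forward and $\ell_d(e)=\Lambda-d_{\bar e}$ if $e$ is backward. Extend $\ell_d$ additively to walks. With the convention $d_{aa}=0$, the triangle inequality shows that every walk $P$ from $a$ to $b$ satisfies
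\begin{equation}\label{eq:walk}
\ell_d(P)\ge d_{ab}\ \text{ if $P$ has no backward arc},\qquad \ell_d(P)\ge\Lambda-d_{ba}\ \text{ if it has exactly one}.
\end{equation}
We write $\ell=\ell_\rho$ and call this the \emph{length}. Every arc has length strictly between $0$ and $\Lambda$.

A \emph{word} is a walk $P$ with distinct endpoints and at most one backward arc. Its \emph{span} $\spn P$ is the arc from its first node to its last node that is backward exactly when $P$ contains a backward arc. Thus \eqref{eq:walk} says that $\ell_d(P)\ge\ell_d(\spn P)$. The word is \emph{tight} if $\ell(P)=\ell(\spn P)$. A \emph{factor} is a nonempty contiguous part of a word.

A \emph{tight cycle} $C$ consists of a tight word of $k_C\ge2$ forward arcs from some $a$ to some $b$, followed by the backward arc from $b$ to $a$. Its length is $\Lambda$. We call $ab$ its \emph{top}.

\begin{lemma}\label{lem:words}
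A tight word repeats no node, and all of its factors are tight words. Replacing a factor by a tight word with the same span gives a tight word. Every nonempty proper subpath of a tight cycle is a tight word.
\end{lemma}
\begin{proof}
A closed subwalk containing a backward arc has length at least $\Lambda$, which exceeds the length of any tight word. Deleting a closed forward subwalk, or replacing a non-tight factor by its span, would shorten the word and contradict \eqref{eq:walk}. The replacement in the second claim preserves the endpoints, the length, and the number of backward arcs. For the third claim, split the cycle into subpaths $P$ and $P'$. Their spans are the two arcs of one pair, so $\ell(\spn P)+\ell(\spn{P'})=\Lambda=\ell(P)+\ell(P')$. Hence \eqref{eq:walk} holds with equality for both.
\end{proof}

\subsection{Multiplicative weights}
We use the following standard guarantee.
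\begin{theorem}[see \cite{AHK12}]\label{thm:mw}
Let $0<\eta\le\frac12$. Give each of $m$ experts weight $1$. In round $t=1,\dots,N$, let $\mathcal D_t$ be the distribution proportional to the weights, observe rewards $x^t_i\in[-1,1]$, and multiply the weight of expert $i$ by $1+\eta x^t_i$. If $N\ge\eta^{-2}\ln m$, then
\[
\max_i\frac1N\sum_t x_i^t\le\frac1N\sum_t\mathbb E_{i\sim\mathcal D_t}[x_i^t]+2\eta .
\]
\end{theorem}

\section{The $(12+\varepsilon)$-approximation for \cmr{}}

\subsection{The covering LP and the algorithm}
\textbf{The covering LP.}
Give each pair $p$ a variable $y_p^+\in[0,B_p-w_p]$ for raising it and a variable $y_p^-\in[0,w_p-A_p]$ for lowering it. Consider
\begin{equation}\label{eq:lp}
\min\ \sum_p (y_p^++y_p^-)\quad\text{s.t.}\quad y^-_{ab}+\sum_{p\in P}y^+_p\ \ge\ w_{ab}-\sum_{p\in P}w_p\quad\text{for every pair $ab$ and $a$--$b$ path $P$.}
\end{equation}
A metric $d\in X$ gives the solution $y^+=(d-w)^+$, $y^-=(w-d)^+$. Conversely, a solution gives the metric $\dist_{w+y^+}$, which lies between $w-y^-$ and $w+y^+$. So LP~\eqref{eq:lp} is equivalent to minimizing $\|d-w\|_1$ over the metrics in $X$. We work with this compact form, and move the triangle inequalities into the objective through
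\[
\viol(d)=\max\Big\{0,\ \max_{a,b,c\text{ distinct}}(d_{ac}-d_{ab}-d_{bc})\Big\}.
\]

\textbf{The perturbed objectives.}
Assume without loss of generality that $\varepsilon\le1$ is a power of two. For a guess $k$ of $\OPT$, set
\[
\Gamma=64k,\qquad \tau=\varepsilon k/24 .
\]
Let $R_1$ be the smallest power of two with $R_1\ge W$, let $R_{j+1}=R_j/2$, and let $r=O(\log(nW))$ be the index with $R_r=\zeta$. Algorithm~\ref{alg:main} computes points $d^{(1)},\dots,d^{(r)}\in X$, which define
\begin{equation}\label{eq:F}
F_j(d)=\|d-w\|_1+\Gamma\cdot\viol(d)+\frac\tau r\sum_{i=1}^j\|d-d^{(i)}\|_\infty .
\end{equation}

\begin{algorithm}[t]
\caption{\textsf{ConstrainedRepair}$(A^0,w^0,B^0,\varepsilon)$}\label{alg:main}
\begin{algorithmic}[1]
\State Compute the consistent form $(A,w,B)$ and the forced pairs $U_0$
\For{$k=1,2,4,\dots,2^{\lceil 2\log_2 n\rceil}$}
\State $d^{(1)}\gets w$
\For{$j=1,\dots,r-1$}
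\State $Y_j\gets\{d\in X:\|d-d^{(j)}\|_\infty\le R_j\}$
\State $d^{(j+1)}\gets$ a point of $Y_j$ with $F_j(d^{(j+1)})\le\min_{Y_j}F_j+\frac{\tau R_j}{2r}$ \hfill\texttt{// Lemma~\ref{lem:step}}
\EndFor
\State $U_k\gets U_0\cup\{p:|d^{(r)}_p-w_p|>\zeta\}$
\EndFor
\State Return $\dist_{b^U}$, where $U$ is a smallest valid set among the $U_k$ with $k\ge1$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:step}
The point $d^{(j+1)}$ can be found with $\tilde O(\varepsilon^{-2}n^3)$ arithmetic operations.
\end{lemma}
\begin{proof}
Write $R=R_j$ and
\[
F_j(d)=\|d-w\|_1+\sum_{i=0}^j c_i\max_{\varphi\in\Phi_i}\varphi(d).
\]
Here $c_0=\Gamma$, and $\Phi_0$ consists of the zero function and the functions $d_{ac}-d_{ab}-d_{bc}$. For $i\ge1$, $c_i=\tau/r$ and $\Phi_i$ consists of the functions $\pm(d_p-d^{(i)}_p)$. Note that $\sum_ic_i\le65k$.

On $Y_j$, every $\varphi$ stays within $3R$ of $\varphi(d^{(j)})$. Let $M_i=\max_{\varphi\in\Phi_i}\varphi(d^{(j)})$. A function with $\varphi(d^{(j)})<M_i-6R$ never attains the maximum on $Y_j$, and we discard it. The remaining functions in $\Phi_i$ satisfy $|\varphi-M_i|\le9R$ on $Y_j$.

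Run one copy of Theorem~\ref{thm:mw} for each $i$, with experts $\Phi_i$ and distributions $\mathcal D^i_t$. In round $t$, choose $d^t\in Y_j$ to minimize
\[
G_t(d)=\|d-w\|_1+\sum_ic_i\,\mathbb E_{\varphi\sim\mathcal D_t^i}[\varphi(d)],
\]
and give expert $\varphi\in\Phi_i$ the reward $(\varphi(d^t)-M_i)/(16R)$. The function $G_t$ is separable. So each coordinate $d_p^t$ can be taken to be $w_p$ or an endpoint of its range, and we break ties toward the smallest value. Since $G_t\le F_j$, we have $G_t(d^t)\le\min_{Y_j}F_j$.

Let $d^{(j+1)}$ be the average of $d^1,\dots,d^N$. Convexity of the $\ell_1$ norm and Theorem~\ref{thm:mw} give
\[
F_j(d^{(j+1)})\le\frac1N\sum_tG_t(d^t)+32\eta R\sum_ic_i\le\min_{Y_j}F_j+2080\,k\eta R .
\]
It suffices to take powers of two $\eta=\Theta(\varepsilon/r)$ and $N=\Theta(\varepsilon^{-2}r^2\log n)$. Each round takes $O(n^3+rn^2)$ operations.
\end{proof}

\begin{lemma}\label{lem:close}
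Every minimizer of $F_j$ over $X$ lies within $\ell_\infty$ distance $R_j$ of $d^{(j)}$.
\end{lemma}
\begin{proof}
For $j=1$ this holds because $X$ has diameter at most $W$. If it holds for $j$, then $\min_{Y_j}F_j=\min_XF_j$. A minimizer $d$ of $F_{j+1}$ therefore satisfies
\[
\min_XF_j+\frac\tau r\|d-d^{(j+1)}\|_\infty\le F_{j+1}(d)\le F_{j+1}(d^{(j+1)})=F_j(d^{(j+1)})\le\min_XF_j+\frac{\tau R_j}{2r}.\qedhere
\]
\end{proof}

For the rest of the analysis, $k$ is the power of two with $\OPT\le k<2\,\OPT$, and $\hd$ is an exact minimizer of $F_r$ over $X$. The algorithm never computes $\hd$, but $\|\hd-d^{(r)}\|_\infty\le\zeta$. Set $\lambda=\viol(\hd)$. Adding $\lambda$ to every entry of $\hd$ gives a metric $\rho$ with positive entries. Tight words and cycles are defined with respect to this $\rho$.

\textbf{Proof overview.}
We must show that $\hd$ differs from $w$ on few pairs, and that $\lambda=0$. The optimality conditions give a flow on tight cycles in which, up to a total error of $\tau$, every modified pair carries at least one unit. After cutting the cycles at pairs of $S$, we are left with words of total weight about $\OPT$. If many pairs were modified, these words would be long. We show that long words have noticeably more distinct chords than they have modified pairs. But the chords are themselves pairs on which $\hd$ and $d^*$ differ, which is a contradiction. A second use of the same count shows that the flow is too small to exhaust the penalty $\Gamma$, and this forces $\lambda=0$.

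\subsection{Loads and arc classes}
Given nonnegative weights on cycles or words, the \emph{load} of an arc is the total weight of those containing it. An arc $e$ is \emph{capped} if it is forward and $\hd_{\bar e}=B_{\bar e}$, or backward and $\hd_{\bar e}=A_{\bar e}$.

\begin{lemma}\label{lem:flow}
There are weights $z_C\ge0$ on tight cycles, and numbers $\pi(e)\ge0$ on arcs, such that:
\begin{enumerate}[label=(\alph*),nosep]
\item $\sum_e|\load(e)-\pi(e)|\le\tau$.
\item If $s(e)(\hd_{\bar e}-w_{\bar e})>0$ then $\pi(e)\ge1$, and if $s(e)(\hd_{\bar e}-w_{\bar e})<0$ then $\pi(e)=0$.
\item If $e$ is not capped, then $\pi(e)\le1$.
\item If $\lambda>0$, then $\sum_Cz_C(k_C-1)=\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
A triangle with $\hd_{ac}-\hd_{ab}-\hd_{bc}=\lambda$ is a tight cycle with $k_C=2$. For weights on tight cycles, let $\phi_p$ be the load of the forward arc of $p$ minus the load of its backward arc. The subgradient optimality condition for $\hd$ gives weights on these triangles, summing to exactly $\Gamma$ if $\lambda>0$, such that
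\[
\phi_p=\sigma_p+\nu_p+\xi_p\qquad\text{for every pair }p.
\]
Here $\sigma_p\in[-1,1]$ equals the sign of $\hd_p-w_p$ whenever $\hd_p\ne w_p$. The vector $\nu$ is normal to $X$, so $\nu_p>0$ only if $\hd_p=B_p$, and $\nu_p<0$ only if $\hd_p=A_p$. The vector $\xi$ is a subgradient of the last term of \eqref{eq:F}, so $\|\xi\|_1\le\tau$.

Define $\pi(e)=\big(s(e)(\sigma_{\bar e}+\nu_{\bar e})\big)^+$. Property (c) is immediate. If $\hd_p>w_p$, then $\hd_p\ne A_p$ and so $\sigma_p+\nu_p\ge1$. Likewise $\hd_p<w_p$ gives $\sigma_p+\nu_p\le-1$. This proves (b).

Among all weightings of tight cycles with the same vector $\phi$, take one of minimum total weight. Suppose some pair $p$ occurs forward in $C$ and is the top of $C'$, with both weights positive. Then $C\neq C'$, and substituting the forward path of $C'$ for $p$ in $C$ gives a tight cycle by Lemma~\ref{lem:words}. Moving weight $\delta$ from both $C$ and $C'$ to this one cycle preserves $\phi$ and lowers the total by $\delta$, a contradiction. Hence $\load(e)=(s(e)\phi_{\bar e})^+$, and the sum in (a) equals $\|\xi\|_1$. Finally, $\sum_Cz_C(k_C-1)=\sum_p\phi_p$, which is the total weight of the original triangles. This proves (d).
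\end{proof}

We now classify arcs by comparing $\hd$ with $d^*$. The \emph{gain} of an arc is
\[
\gamma(e)=s(e)\,(\hd_{\bar e}-d^*_{\bar e}).
\]
An arc is \emph{positive} or \emph{negative} according to the sign of its gain. A pair with $\hd_p\ne d_p^*$ has one arc of each kind, and the other pairs have neither. Let $J$ be the set of positive arcs, let $J_0=\{e\in J:\bar e\notin S\}$, and let $S'=\{p\in S:\hd_p\ne d^*_p\}$. Then $|J|=|J_0|+|S'|$. A word is \emph{admissible} if it is tight and has no negative arc.

\begin{lemma}\label{lem:classes}
The following hold.
\begin{enumerate}[label=(\alph*),nosep]
\item A tight word $P$ with $j$ arcs has $\gamma(\spn P)\ge\sum_{e\in P}\gamma(e)+(j-1)\lambda$.
\item Every $e\in J_0$ has $\pi(e)\ge1$. The total load of negative arcs is at most $|S'|+\tau$.
\item There is a weighting of admissible words, of total weight at most $|S'|+\tau$, in which no arc has load greater than $\load(e)$ and every positive arc has load exactly $\load(e)$. If $\lambda>0$, equality holds for every arc that is not negative.
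\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Property (a).} We have $\gamma(e)=\ell(e)-\ell_{d^*}(e)-s(e)\lambda$. Whether or not $P$ has a backward arc, $\sum_{e\in P}s(e)-s(\spn P)=j-1$. The claim follows from $\ell(P)=\ell(\spn P)$ and $\ell_{d^*}(P)\ge\ell_{d^*}(\spn P)$.

\textbf{Property (b).} Outside $S$ we have $d^*=w$. By Lemma~\ref{lem:flow}(b), positive arcs there have $\pi\ge1$ and negative arcs there have $\pi=0$. A capped arc cannot be negative, because $d^*\in X$. So each of the $|S'|$ remaining negative arcs has $\pi\le1$. Now apply Lemma~\ref{lem:flow}(a).

\textbf{Property (c).} By \eqref{eq:walk}, a tight cycle has total gain $\Lambda-\ell_{d^*}(C)-(k_C-1)\lambda\le-\lambda$. So it has a negative arc if it has a positive arc, or if $\lambda>0$. Discard the cycles without negative arcs. From every other cycle delete the negative arcs, and give each remaining nonempty piece the weight of the cycle. The pieces are admissible by Lemma~\ref{lem:words}. A cycle yields at most one piece per negative arc, so (b) bounds the total weight.
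\end{proof}

\subsection{Counting chords}
Capped arcs may have very large loads, so we count only part of the load. A \emph{marked word} is an admissible word in which each arc is labeled marked or unmarked. A \emph{letter} is an arc with its label. There are finitely many marked words, since tight words repeat no node. Given a weighting $z$ of marked words, let
\[
m(P)=\sum_{Q,Q'}z(QPQ')
\]
be the total weight of occurrences of $P$ as a factor. Here $Q$ and $Q'$ may be empty, and sequences that are not marked words have weight zero. For a single letter, $m$ is its load.

\begin{lemma}\label{lem:exchange}
Any weighting of marked words can be replaced by one with the same total weight and the same load on every letter, such that for all marked words $P,P'$ with $\spn P=\spn{P'}$ and every letter $g$,
\begin{equation}\label{eq:exchange}
m(Pg)\,m(P')=m(P'g)\,m(P)\qquad\text{and}\qquad m(gP)\,m(P')=m(gP')\,m(P).
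\end{equation}
\end{lemma}
\begin{proof}
Among the weightings with the given total and loads, let $z$ maximize $-\sum_Pz(P)\ln z(P)$. We claim that
\begin{equation}\label{eq:swap}
z(Q_1PQ_2)\,z(Q_3P'Q_4)=z(Q_1P'Q_2)\,z(Q_3PQ_4)
\end{equation}
for all $Q_1,\dots,Q_4$. Suppose the left side is smaller. The two words on the right then have positive weight, and the two on the left are marked words by Lemma~\ref{lem:words}. Add $\delta$ to each word on the left and subtract $\delta$ from each word on the right. This preserves the total and the loads, and is feasible for small $\delta>0$. If the left side of \eqref{eq:swap} is positive, the derivative of the objective at $\delta=0$ is the logarithm of the right side divided by the left side, which is positive. Otherwise some word of weight zero gains weight, and the derivative is $+\infty$. Both cases contradict the choice of $z$, and the reverse inequality is symmetric.

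Summing \eqref{eq:swap} over all $Q_1,Q_3,Q_4$ and all $Q_2$ that begin with $g$ gives the first identity. The second is analogous.
\end{proof}

\begin{lemma}\label{lem:count}
Consider a weighting of marked words of total weight $T$, in which every marked letter has load at most $1$. Let $L$ be the total load of marked letters, and let $\mathcal H$ be a set of arcs.
\begin{enumerate}[label=(\alph*),nosep]
\item If $\mathcal H$ contains the span of every admissible word that uses an arc with positive marked load, then $L\le2T+\frac34|\mathcal H|$.
\item If $\mathcal H$ contains the span of every admissible word with at least two arcs, then $L\le2T+|\mathcal H|$.
\end{enumerate}
\end{lemma}
Note that nothing is assumed about the loads of unmarked letters.
\begin{proof}
By Lemma~\ref{lem:exchange} we may assume \eqref{eq:exchange}.

\textbf{Windows.} A \emph{window} is a marked word $eMg$ in which $e$ and $g$ are marked letters and $M$ is possibly empty. Its \emph{width} is one more than the number of marked letters in $M$. Its \emph{chords} are $h=\spn{eM}$ and $h'=\spn{Mg}$. Give a window of width $i$ the mass $\omega_i\,m(eMg)$, where
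\[
\omega_i=2^{-i}\ \text{ for part (a)},\qquad \omega_2=1\text{ and all other }\omega_i=0\ \text{ for part (b)}.
\]
In both parts, the chords of every window of positive mass lie in $\mathcal H$. Let $\Omega$ be the total mass. A word with $q$ marked letters contributes its weight times $\sum_{j=0}^{q-1}(1-2^{-j})$ in part (a), and times $(q-2)^+$ in part (b). Both quantities are at least $q-2$, so
\begin{equation}\label{eq:many}
\Omega\ge L-2T .
\end{equation}
It remains to bound $\Omega$ from above, and we may assume $\Omega>0$.

Let $\mu(e,h,h',g)$ be the total mass of the windows with these four arcs. Any three of the arcs determine the fourth, by comparing endpoints and the numbers of backward arcs. We denote marginals of $\mu$ by the variables that are kept. For example, $\mu(e,h')$ is the total mass of the windows with first letter $e$ and second chord $h'$. Sums over $(e,h,h',g)$ range over the support of $\mu$.

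\textbf{Two factorizations.} By \eqref{eq:exchange}, the ratio $m(eMg)/m(eM)$ depends only on $h$ and $g$. The width depends only on $M$. So for fixed $h$, the mass $\mu(e,h,h',g)$ is a function of $e$ times a function of $g$. The same holds for fixed $h'$, by the second identity in \eqref{eq:exchange}. Therefore
\[
\mu(e,h,h',g)\,\mu(h)=\mu(e,h)\,\mu(h,g),\qquad \mu(e,h,h',g)\,\mu(h')=\mu(e,h')\,\mu(h',g).
\]
Multiply these equations, take square roots, sum, and apply the Cauchy--Schwarz inequality to get
\begin{equation}\label{eq:cs}
\sum\mu(e,h,h',g)\sqrt{\mu(h)\mu(h')}\le\sqrt{Z_1Z_2},
\end{equation}
where $Z_1=\sum\mu(e,h)\mu(e,h')$ and $Z_2=\sum\mu(h,g)\mu(h',g)$. Under the probability distribution $\mu/\Omega$, each chord has entropy at most $\ln|\mathcal H|$. So $\ln\mu(h)$ and $\ln\mu(h')$ both have expectation at least $\ln(\Omega/|\mathcal H|)$. By Jensen's inequality, the left side of \eqref{eq:cs} is at least $\Omega^2/|\mathcal H|$. Hence
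\begin{equation}\label{eq:main}
\Omega^2\le|\mathcal H|\sqrt{Z_1Z_2}.
\end{equation}

\textbf{Part (b).} Since $(e,h,h')$ determines $g$, we have $Z_1\le\sum_e\mu(e)^2$. Also $\mu(e)\le m(e)\le1$, so $Z_1\le\Omega$. Symmetrically $Z_2\le\Omega$. Now \eqref{eq:main} gives $\Omega\le|\mathcal H|$.

\textbf{Part (a).} Here we also use the order of the arcs along a word. Fix a marked letter $e$ with $m(e)>0$, and draw a word containing $e$ with probability proportional to its weight. Suppose that $q$ marked letters follow $e$. Let $\alpha_i$ and $\beta_i$ be the lengths, measured from the end of $e$, to the start and to the end of the $i$th of them. Then
\[
0\le\alpha_1<\beta_1\le\alpha_2<\beta_2\le\cdots .
\]
Put $x=\sum_{i\le q}\omega_i=1-2^{-q}$, so that $\mu(e)=m(e)\,\mathbb E[x]$. Use primes for a second, independent draw.

Every tuple in the support of $\mu$ satisfies $\ell(h)-\ell(e)<\ell(h')$. For the window from $e$ to the $i$th following marked letter, $\ell(h)-\ell(e)=\alpha_i$ and $\ell(h')=\beta_i$. The terms of $Z_1$ involving $e$ therefore sum to at most
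\begin{equation}\label{eq:sym}
m(e)^2\,\mathbb E\sum_{i\le q,\,j\le q'}2^{-i-j}\,\mathbf 1[\alpha_i<\beta'_j]
=\frac{m(e)^2}{2}\,\mathbb E\sum_{i\le q,\,j\le q'}2^{-i-j}\big(\mathbf 1[\alpha_i<\beta'_j]+\mathbf 1[\alpha'_j<\beta_i]\big).
\end{equation}
Say that $(i,j)$ \emph{overlaps} if both indicators equal $1$. If $(i,j)$ and $(i',j')$ both overlapped, with $i<i'$ and $j>j'$, we would have
\[
\alpha'_j<\beta_i\le\alpha_{i'}<\beta'_{j'}\le\alpha'_j,
\]
which is impossible. So each value of $i+j$ belongs to at most one overlapping index pair. For $q,q'\ge1$, the sum on the right of \eqref{eq:sym} is thus at most
\[
xx'+\sum_{t=2}^{q+q'}2^{-t}=xx'+\frac12-(1-x)(1-x')=x+x'-\frac12\le\frac34(x+x').
\]
If $q=0$ or $q'=0$, the sum is empty and the final bound still holds. Hence \eqref{eq:sym} is at most $\frac34m(e)^2\,\mathbb E[x]\le\frac34\mu(e)$. Summing over $e$ gives $Z_1\le\frac34\Omega$. The same argument, reading words backward from $g$, gives $Z_2\le\frac34\Omega$. Now \eqref{eq:main} gives $\Omega\le\frac34|\mathcal H|$.

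In both parts, the claim follows from \eqref{eq:many}.
\end{proof}

\subsection{Approximation analysis}\label{sec:analysis}
We apply Lemma~\ref{lem:count} twice to the words from Lemma~\ref{lem:classes}(c), whose total weight is $T\le\OPT+\tau$. To \emph{mark} an arc $e$ with positive load means to label each of its occurrences as marked with probability $\min\{1,1/\load(e)\}$, splitting the weights of words accordingly. If $e$ has load $\load(e)$ in these words, its marked load becomes $\min\{1,\load(e)\}$.

\begin{lemma}\label{lem:support}
$|J_0|\le11\,\OPT+12\tau$.
\end{lemma}
\begin{proof}
Mark the arcs of $J_0$. They have $\pi\ge1$, so $L\ge|J_0|-\tau$ by Lemma~\ref{lem:flow}(a). By Lemma~\ref{lem:classes}(a), an admissible word that uses a positive arc has a positive span. So Lemma~\ref{lem:count}(a) applies with $\mathcal H=J$, and gives
\[
|J_0|-\tau\le2(\OPT+\tau)+\tfrac34(|J_0|+\OPT).\qedhere
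\]
\end{proof}

\begin{lemma}\label{lem:metric}
$\lambda=0$, that is, $\hd$ is a metric.
\end{lemma}
\begin{proof}
Suppose that $\lambda>0$. If consecutive forward arcs $ab$ and $bc$ of a tight cycle were both capped, then $\rho_{ac}=\rho_{ab}+\rho_{bc}$ would give
\[
\hd_{ac}=B_{ab}+B_{bc}+\lambda>B_{ac},
\]
because $B$ is a metric. This contradicts $\hd\in X$. So a tight cycle has at least $(k_C-1)/2$ uncapped forward arcs. By Lemma~\ref{lem:flow}(d), the total load of uncapped forward arcs is at least $\Gamma/2=32k$.

We now bound this load from above. The negative arcs account for at most $\OPT+\tau$. Mark all other uncapped forward arcs. They keep their loads in Lemma~\ref{lem:classes}(c) and have $\pi\le1$, so their total load is at most $L+\tau$. Since $\lambda>0$, Lemma~\ref{lem:classes}(a) shows that every admissible word with at least two arcs has a positive span. Lemma~\ref{lem:count}(b) with $\mathcal H=J$, followed by Lemma~\ref{lem:support}, gives
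\[
L\le2(\OPT+\tau)+|J|\le14\,\OPT+14\tau .
\]
The total is thus at most $15\,\OPT+16\tau<32k$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
For every constant $\varepsilon>0$, Algorithm~\ref{alg:main} is a deterministic $(12+\varepsilon)$-approximation for \cmr{} that runs in $\tilde O(n^3)$ time. This holds both for asymmetric and for symmetric distances.
\end{theorem}
\begin{proof}
Let $U=U_k$ for the correct guess $k$, and recall that $\|\hd-d^{(r)}\|_\infty\le\zeta$.

\textbf{Validity.} For $p\notin U$ we have $w_p=w^0_p+\zeta$ and $|\hd_p-w_p|\le2\zeta$. For $p\in U$ we have $A^0_p\le\hd_p\le B_p^0+\zeta$. So every pair satisfies $a^U_p-\zeta\le\hd_p\le b^U_p+3\zeta$. Let $P$ be a path between the endpoints of a pair $p$. It has at most $n-1$ pairs, and Lemma~\ref{lem:metric} gives
\[
a_p^U\le\hd_p+\zeta\le\sum_{p'\in P}\hd_{p'}+\zeta\le\sum_{p'\in P}b^U_{p'}+3n\zeta<\sum_{p'\in P}b^U_{p'}+1 .
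\]
Since $a^U$ and $b^U$ are integral, $a^U\le\dist_{b^U}$. So $U$ is valid by Lemma~\ref{lem:valid}.

\textbf{Cost.} Let $p\in U\setminus S$. By \eqref{eq:dstar}, $p\notin U_0$, so $|d^{(r)}_p-w_p|>\zeta$. Hence $\hd_p\ne w_p=d^*_p$, and one arc of $p$ lies in $J_0$. Lemma~\ref{lem:support} now gives
\begin{equation}\label{eq:cost}
|U|\le|S|+|J_0|\le12\,\OPT+12\tau\le(12+\varepsilon)\,\OPT .
\end{equation}

\textbf{Runtime.} The algorithm makes $O(r\log n)$ calls to Lemma~\ref{lem:step} and $O(\log n)$ all-pairs shortest path computations. This is $\tilde O(\varepsilon^{-2}n^3)$ arithmetic operations. All iterates are dyadic rationals, and gain $O(\log N)$ bits per phase. Each expert weight is a product of $N$ dyadic numbers. So exact arithmetic needs only $\mathrm{poly}(\log(nW),1/\varepsilon)$ bits per number.

\textbf{Symmetric distances.} Every step commutes with reversing all pairs, including the tie-breaking rule in Lemma~\ref{lem:step}. On a symmetric input the output is therefore symmetric. Its cost in unordered pairs is half its cost in ordered pairs. The optimum over ordered pairs is at most twice the symmetric optimum over unordered pairs, so the factor is unchanged.
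\end{proof}

\section{Special Cases of \cmr{}}\label{sec:special}

\subsection{No constraints}
\mvd{} is the case where $A^0_p=0$ and $B^0_p=W$ for all $p$. Here no arc carries a large load, which permits a shorter and sharper count.

\begin{theorem}\label{thm:free}
For \mvd{}, Algorithm~\ref{alg:main} is a deterministic $\tilde O(n^3)$-time $(6+\varepsilon)$-approximation.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:metric}, $\rho=\hd$. The bounds are the constants $A_p=\zeta$ and $B_p=W+\zeta$. In a tight cycle, each forward pair has a smaller value than the top, and the top has value at least $2\zeta$. So capped arcs have no load. Lemma~\ref{lem:flow} then gives $\sum_e(\load(e)-1)^+\le\tau$.

Start from the words of Lemma~\ref{lem:classes}(c). Delete a fraction of the occurrences of each overloaded arc, so that its load becomes $1$. Each deletion splits a word into at most two, so the total weight grows by at most $\tau$. Then add one-arc words until every positive arc has load exactly $1$. By Lemma~\ref{lem:classes}(b), this adds at most $|S'|+\tau$. The total weight is now $T\le2|S'|+3\tau$. Apply Lemma~\ref{lem:exchange} with all letters unmarked.

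Let $I$ be the sum of $m(efg)$ over all admissible three-arc words with $f\in J$. For such a word, $\spn{ef}$ and $\spn{fg}$ are positive and so have load $1$. Then \eqref{eq:exchange} gives
\[
m(efg)=m(ef)\,m(\spn{ef}g)=m(fg)\,m(e\spn{fg}).
\]
By the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:amgm}
m(efg)\le\tfrac12\,m(ef)\,m(e\spn{fg})+\tfrac12\,m(fg)\,m(\spn{ef}g).
\end{equation}
Fix $e$. The unordered pair $\{f,\spn{fg}\}$ consists of two distinct positive arcs. It determines $f$, which is the shorter one, and hence also $g$. Since $\sum_{h\in J}m(eh)\le m(e)\le1$,
\[
\sum_{f,g}m(ef)\,m(e\spn{fg})\le\frac12\Big(\sum_{h\in J}m(eh)\Big)^2\le\frac12\sum_{h\in J}m(eh).
\]
Let $T_1$ and $T_2$ be the weights of the words that begin and end, respectively, with a positive arc. Then $\sum_e\sum_{h\in J}m(eh)=|J|-T_1$. The second term of \eqref{eq:amgm} is handled symmetrically. Every occurrence of a positive arc is first, last, or counted in $I$, so
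\[
|J|-T_1-T_2\le I\le\tfrac14(2|J|-T_1-T_2).
\]
Hence $|J|\le\frac32(T_1+T_2)\le3T\le6|S'|+9\tau$. As in \eqref{eq:cost},
\[
|U|\le|S|+|J_0|=|S\setminus S'|+|J|\le6\,\OPT+9\tau\le(6+\varepsilon)\,\OPT.\qedhere
\]
\end{proof}

\subsection{Ultrametrics}
Suppose the input is symmetric and the output must be an ultrametric. As in Lemma~\ref{lem:valid}, a set $U$ is valid exactly when $a^U_p\le\max_{p'\in P}b^U_{p'}$ for every pair $p$ and every path $P$ between its endpoints. The repair is then given by bottleneck path distances. Following~\cite{CFLM22,BLL26}, replace the $i$th smallest number in the input by $n^i$. A path has fewer than $n$ pairs, so the condition above is equivalent to $a^U_p\le\sum_{p'\in P}b^U_{p'}$ for the new values. The valid sets are therefore those of a \cmr{} instance with $\log W=O(n^2\log n)$. Theorem~\ref{thm:main} gives a $(12+\varepsilon)$-approximation for ultrametric repair with interval constraints. Its runtime is polynomial, though no longer near-cubic.

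\section{Conclusion and Discussion}
Metric repair admits a constant-factor approximation under arbitrary interval constraints, and the approximation can be computed combinatorially in $\tilde O(n^3)$ time. This extends to general distances the combination of hard constraints, constant factor, and near-cubic time that was known for \ccc{}~\cite{FKKT25,Vel25}. In particular, it improves the $O(\OPT^{1/3})$ factor of~\cite{FRV18} for increase-only repair to a constant.

We do not claim that our constants are tight. The reduction from \textsc{Vertex Cover}~\cite{FRV18} is a barrier only at factor $2$, and for \ccc{} itself the specialized algorithms give much better factors than ours. One open question is whether the constraints make general metric repair any harder to approximate. Another concerns the runtime, which depends polylogarithmically on $W$ because the algorithm passes through every scale of the input. Removing this dependence would also give a near-cubic algorithm for constrained ultrametric repair.

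\end{document}
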